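\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Rn}{\mathbb{R}^n}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\divg}{\operatorname{div}}
\newcommand*{\dist}{\operatorname{dist}}
\newcommand*{\loc}{\mathrm{loc}}

\title[Gibbons' conjecture for the $p$-Laplace equation]{Gibbons' conjecture for the $p$-Laplace equation in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Gibbons' conjecture for $-\Delta_p u=u-u^3$ in $\Rn$ is true if and only if $p\le 2$ or $n\le 3$. The positive part follows from a symmetry theorem valid for every $p>1$ and for merely continuous nonlinearities. The counterexamples are modelled on higher dimensional catenoids.
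\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the one-dimensional symmetry of entire solutions of
\begin{equation}\label{eq}
-\Delta_p u=f(u),\qquad |u|\le 1\quad\text{in }\Rn,
\end{equation}
where $n\ge2$, $1<p<\infty$ and $f\in C([-1,1])$. We write $x=(x',x_n)\in\R^{n-1}\times\R$. Gibbons' conjecture for \eqref{eq} asserts that a solution satisfying
\begin{equation}\label{lim}
\lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\quad\text{uniformly in }x'
\end{equation}
is a function of $x_n$ alone.

Solutions are understood weakly in $W^{1,p}_{\loc}(\Rn)$. By \cite{DiBe}, \cite{Tol} they satisfy uniform $C^{1,\alpha}$-estimates, so the set of all solutions of \eqref{eq} is compact in $C^1_{\loc}(\Rn)$. In particular \eqref{lim} forces $f(\pm1)=0$. We put $p'=p/(p-1)$ and define the potential $W\in C^1([-1,1])$ by
\[
W'=-f,\qquad \min_{[-1,1]}W=0 .
\]
We call $(a,b)\subset[-1,1]$ a \emph{transition interval} if $W(a)=W(b)=0$ and $W>0$ in $(a,b)$. Its \emph{width} is
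\[
\int_a^b\big(p'W(t)\big)^{-1/p}\,dt\in(0,+\infty].
\]
This is the thickness of the planar layer joining $a$ to $b$.

\subsection{One-dimensional symmetry}
Our first result requires nothing of $f$ beyond continuity and, in high dimensions, a condition on the widths.

\begin{theorem}\label{thm1}
Let $n\ge2$, $1<p<\infty$, $f\in C([-1,1])$, and let $u$ solve \eqref{eq}--\eqref{lim}. Then $u$ depends only on $x_n$ in each of the following cases:
\begin{enumerate}
\item[(i)] every transition interval has infinite width;
\item[(ii)] $u$ is non-decreasing in $x_n$;
\item[(iii)] $n\le3$.
\end{enumerate}
\end{theorem}

For $p=2$ the conjecture was proved by Ghoussoub and Gui \cite{GG} when $n\le3$, and in all dimensions by Barlow, Bass and Gui \cite{BBG}, Berestycki, Hamel and Monneau \cite{BHM} and Farina \cite{Fa}. The usual hypothesis is that $f$ is Lipschitz and non-increasing near $\pm1$.

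For $p\ne2$, the sliding and moving plane methods are obstructed by the lack of a general strong comparison principle at critical points. Symmetry results under monotonicity, stability or minimality assumptions can be found in \cite{FSV}, \cite{FV}. Esposito, Farina, Montoro and Sciunzi \cite{EFMS} proved the conjecture itself when
\[
\frac{2n+2}{n+2}<p<2,\qquad f\in C^1([-1,1]),\qquad f'(\pm1)<0,\qquad \{f=0\}\text{ is finite}.
\]
The lower bound on $p$ is inherited from the comparison principles of \cite{DS}. Le \cite{Le} has recently improved those principles and lowered the bound to $3/2$. We also refer to \cite[Section 6]{Le} for an account of a sliding argument which does not need $f$ to be differentiable at $\pm1$.

As a first application of Theorem \ref{thm1} we obtain the whole singular range, with no condition on the zeros of $f$ and no monotonicity near $\pm1$.

\begin{corollary}\label{cor1}
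Let $n\ge2$, $1<p\le2$ and let $f$ be Lipschitz on $[-1,1]$. Then every solution of \eqref{eq}--\eqref{lim} depends only on $x_n$, and $\partial_nu>0$ in $\Rn$.
\end{corollary}

\subsection{Layers of finite width in dimension $n\ge4$}
In the situation left out by Theorem \ref{thm1} the conjecture fails.

\begin{theorem}\label{thm2}
Let $n\ge4$ and $1<p<\infty$. Let $f\in C([-1,1])$ be of bounded variation and non-increasing near $-1$ and near $1$, with $f(\pm1)=0$. Assume that $(-1,1)$ is a transition interval of finite width. Then \eqref{eq}--\eqref{lim} has a solution which is not one-dimensional.
\end{theorem}

\begin{remark}
The solution consists of a planar layer and, below it, a layer modelled on a catenoid. The dimension enters because catenoids of $\Rn$ lie in a slab exactly when $n\ge4$. Catenoidal layers of finite width were constructed by Liu, Wang and Wei \cite{LWW} for a free boundary problem for the Laplacian, by Lyapunov--Schmidt reduction. We use instead a fixed point argument, together with a sweeping by catenoid-like barriers in the spirit of the half-space theorem of Hoffman and Meeks \cite{HM}. We do not know whether the bounded variation and monotonicity assumptions on $f$ can be dropped from Theorem \ref{thm2}.
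\end{remark}

Together the two theorems decide the conjecture for the standard double-well potentials.

\begin{corollary}\label{cor2}
Let $n\ge2$, $p>1$, $m>1$ and $f(t)=t(1-t^2)^{m-1}$. All solutions of \eqref{eq}--\eqref{lim} are one-dimensional if and only if $p\le m$ or $n\le3$. In particular, for $f(t)=t-t^3$ this happens if and only if $p\le2$ or $n\le3$.
\end{corollary}

\section{Main ideas behind the proof of Theorem \ref{thm1}}
The strategy comes from the work of Dutta and Thizy \cite{DT} on positive solutions of $\Delta_pv=\lambda v^{p-1}$ trapped between two multiples of an exponential. They pass to $\log v$, which obeys a sharp gradient bound and differs from a linear function by a bounded amount. They then use translations to make an extremum of a directional derivative of $\log v$ attained. A non-zero extremum is automatically attained at a non-critical point. There the classical strong maximum principle applies, and it propagates by connectedness. No comparison principle across critical points is needed, which is why the idea suits Gibbons' conjecture.

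In our problem the logarithm is replaced by the inverse of the planar layer, and the sharp gradient bound is Modica's inequality.

\begin{lemma}\label{modica}
Every solution $v$ of \eqref{eq} satisfies $|\nabla v|^p\le p'W(v)$ in $\Rn$.
\end{lemma}

For smoother potentials this is due to Modica \cite{Mo} and to Caffarelli, Garofalo and Seg\`ala \cite{CGS}. Since $f$ is only continuous, we give a proof in the Appendix by the two-point method, for which see \cite{AX}.

We shall use several changes of the unknown. Let $P$ be a positive $C^1$ function on a subinterval of $[-1,1]$, and set
\begin{equation}\label{PEG}
E:=P-W,\qquad G':=(p'P)^{-1/p}.
\end{equation}
Then $(p-1)G''=-(G')^{p+1}P'$. Hence, if $v$ solves \eqref{eq}, the function $w=G(v)$ is a weak solution of
\begin{equation}\label{chg}
\Delta_pw=-G'(v)^{p-1}\Big(|\nabla w|^pE'(v)+\big(|\nabla w|^p-1\big)W'(v)\Big)
\end{equation}
in any open set where it is defined. The right-hand side is continuous.

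Given a transition interval $(a,b)$, let $g$ be a primitive of $(p'W)^{-1/p}$ on $(a,b)$. For a solution $v$ of \eqref{eq} we define
\[
\Omega_v:=\{a<v<b\},\qquad \psi_v:=g(v)-x_n\ \text{ in }\Omega_v .
\]
Our goal is to show that $\psi_u$ is constant. We first look at the case in which an extremum is attained; compare \cite[Lemma 2.2]{DT}.

\begin{lemma}\label{equality}
Suppose that $\psi_v$ attains its supremum or its infimum over $\Omega_v$, with value $c$. Then $v=g^{-1}(x_n+c)$ in the whole set $\Sigma_c:=\{x\in\Rn: x_n+c\in g((a,b))\}$.
\end{lemma}

\begin{proof}
The set $S=\{x\in\Sigma_c:v(x)=g^{-1}(x_n+c)\}$ is non-empty and relatively closed in $\Sigma_c$. Each of its points is an extremum point of $\psi_v$, so that $w=g(v)$ has gradient $e_n$ there. Near such a point we subtract $\Delta_px_n=0$ from \eqref{chg}, in which $E=0$. This gives
\[
\divg(A(x)\nabla\psi_v)=B(x)\cdot\nabla\psi_v ,
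\]
with $A$ bounded and uniformly elliptic and $B$ bounded. By the strong maximum principle \cite[Theorem 8.19]{GT}, $S$ is open. Since $\Sigma_c$ is connected, $S=\Sigma_c$.
\end{proof}

If the width is infinite, any two of the sets $\Sigma_c$ intersect. It is therefore enough to find a \emph{single} limit $v$ of horizontal translates of $u$ for which the full oscillation is attained, that is, both the supremum and the infimum.

Here we must depart from \cite{DT}. Equation \eqref{chg} cannot be differentiated, and it is not invariant under adding constants to $w$. We maximize the difference $\psi_v(x)-\psi_v(y)$ in place of a derivative, and we have to prevent two losses of compactness.

First, the values $v(x)$, $v(y)$ may approach $a$ or $b$. We exclude this by perturbing $W$ in the definition of $g$; perturbed one-dimensional profiles are also the barriers in Savin's work \cite{Sa}. Second, $|x'-y'|$ may tend to infinity. We exclude this by a concave penalization, as in the method of Ishii and Lions \cite{IL}. All the maxima occur at non-critical points, where the following standard fact is available. Its proof is recalled in the Appendix.

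\begin{lemma}\label{twopoint}
Let $w_1,w_2$ be $C^1$ weak solutions of $\Delta_pw_i=F_i$ near $x_0$ and $y_0$ respectively, with $F_i$ continuous. Suppose that $w_1(x)-w_2(y)-\Psi(x-y)$ has a local maximum at $(x_0,y_0)$, where $\Psi$ is $C^2$ near $x_0-y_0$ and $\xi:=\nabla\Psi(x_0-y_0)\neq0$. If $\lambda$ is the least eigenvalue of $D^2\Psi(x_0-y_0)$, then
\[
F_1(x_0)-F_2(y_0)\le4\min\{1,p-1\}\,|\xi|^{p-2}\min\{0,\lambda\}.
\]
\end{lemma}

We also use its one-point counterpart. Let $w$ be continuous, with $\Delta_pw\ge F$ weakly and $F$ continuous. Then
\begin{equation}\label{visc}
\varphi\in C^2\text{ touches }w\text{ from above at }x_0,\quad\nabla\varphi(x_0)\ne0\quad\Longrightarrow\quad\Delta_p\varphi(x_0)\ge F(x_0).
\end{equation}
Otherwise the weak comparison principle in a small ball would give $w\le\varphi+|x-x_0|^4-\eps$ for some $\eps>0$. The symmetric statement holds for supersolutions.

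\section{Proof of the main results}
We begin with the perturbation of the potential.

\begin{lemma}\label{perturb}
Let $W(a)=0$ and $W>0$ in $(a,b)$. Let $\sigma\in C^1([a,b])$ with $\sigma(a)<0$, and assume that $W(b)>0$ or $\sigma(b)>0$. For small $\eta>0$ there are $a_\eta\in(a,b)$, tending to $a$ as $\eta\to0$, and a positive $P\in C^1((a_\eta,b])$ such that, in the notation \eqref{PEG},
\[
|E-\eta\sigma|\le\eta^2,\qquad E'\le\eta\sigma'+\eta^2,\qquad \lim_{t\downarrow a_\eta}G(t)=-\infty .
\]
\end{lemma}

\begin{proof}
Let $V=W+\eta\sigma$. We have $V(a)<0$, and for each $t\in(a,b)$ we have $V>0$ on $[t,b]$ when $\eta$ is small. So the largest zero $a_\eta$ of $V$ tends to $a$, and $V'(a_\eta)\ge0$. Choose $\delta\in(0,\eta^2)$ so small that $V'\ge-\eta^2$ at all points of $(a_\eta,b]$ where $V\le\delta$. Put
\[
P=\chi(V),\qquad \chi(s)=\int_0^s\min\{1,(r/\delta)^p\}\,dr .
\]
Then $0\le V-P\le\delta$ and $P'-V'=(\chi'(V)-1)V'\le\eta^2$. Finally $P(t)\le C_\delta(t-a_\eta)^{p+1}$, so $P^{-1/p}$ is not integrable at $a_\eta$.
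\end{proof}

Given a solution $u$ of \eqref{eq}--\eqref{lim}, we denote by $\mathcal U$ the closure in $C^1_{\loc}(\Rn)$ of its translates in the variable $x'$. This is a compact set of solutions, invariant under these translations, and \eqref{lim} holds uniformly on $\mathcal U$.

\begin{lemma}\label{wells}
If \eqref{eq}--\eqref{lim} has a solution, then $W(\pm1)=0$. Hence $\{W>0\}$ is the union of the transition intervals.
\end{lemma}

\begin{proof}
Suppose $W(1)>0$. Apply Lemma \ref{perturb} with $a$ the largest zero of $W$, $b=1$, $\sigma(t)=-2-t$ and a small $\eta$, so that $E'<0$. Consider $G(v(x))-x_n$ for $v\in\mathcal U$ and $v(x)>a_\eta$. Both $G$ and $-x_n$ are bounded above, the latter by \eqref{lim}. Thus along a maximizing sequence $x_n$ is bounded and $v(x)$ stays away from $a_\eta$. After translating in $x'$ we see that the maximum is attained. At the maximum point $\nabla (G(v))=e_n$, and \eqref{visc} and \eqref{chg} give $0\ge-G'(v)^{p-1}E'(v)>0$, which is absurd. The same argument applied to $-u(x',-x_n)$ gives $W(-1)=0$.
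\end{proof}

The next lemma is responsible for the restriction $n\le3$.

\begin{lemma}\label{slab}
Let $n\le3$, let $v$ solve \eqref{eq} and let $(a,b)$ be a transition interval. If $x_n$ is bounded on $\Omega_v$, then $\nabla_{x'}v=0$ in $\Omega_v$.
\end{lemma}

\begin{proof}
By Lemma \ref{modica}, $\nabla v=0$ wherever $v\in\{a,b\}$. Therefore
\begin{equation}\label{trunc}
\bar v:=\min\{b,\max\{a,v\}\}\in C^1(\Rn),\qquad\nabla\bar v=\mathbf 1_{\Omega_v}\nabla v .
\end{equation}
Test \eqref{eq} with $\varphi\chi_\eps(v)$, where $\varphi\in C^\infty_c(\Rn)$ and $\chi_\eps(t)=\min\{1,\eps^{-1}\dist(t,\R\setminus(a,b))\}$. On $\{0<\chi_\eps(v)<1\}$ we have $|\nabla v|^p\le p'W(v)\le C\eps$, and the measure of this set tends to zero locally. In the limit we get $\Delta_p\bar v=F:=W'(v)\mathbf 1_{\Omega_v}$.

Thus $\bar v$ minimizes the convex functional $\zeta\mapsto\int\frac1p|\nabla\zeta|^p+F\zeta$ under compactly supported perturbations. We differentiate at $t=0$ along $\bar v(x+tX(x))$, with $X\in C^1_c(\Rn;\Rn)$, and use $F\nabla\bar v=\nabla (W(\bar v))$. This yields
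\[
\int_{\Omega_v}\Big(\frac1p|\nabla v|^p+W(v)\Big)\divg X\,dx=\int_{\Omega_v}|\nabla v|^{p-2}\langle DX\,\nabla v,\nabla v\rangle\,dx .
\]
As $x_n$ is bounded on $\Omega_v$, we may take $X=\zeta(x')^2x_ne_n$ with $\zeta\in C_c^1(\R^{n-1})$. By Lemma \ref{modica} the bracket on the left is at least $|\nabla v|^p$, so
\[
\int_{\Omega_v}\zeta^2|\nabla v|^{p-2}|\nabla_{x'}v|^2\,dx\le2\int_{\Omega_v}\zeta x_n|\nabla v|^{p-2}\,\partial_nv\,\nabla_{x'}v\cdot\nabla\zeta\,dx .
\]
By the Cauchy--Schwarz inequality the left-hand side is at most $C\int_{\R^{n-1}}|\nabla\zeta|^2dx'$. Since $n-1\le2$, this can be made arbitrarily small with $\zeta=1$ on any given ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix a transition interval $(a,b)$. For $v\in\mathcal U$ and $x,y\in\Omega_v$ we set
\[
D(v,x,y):=\psi_v(x)-\psi_v(y).
\]
The proof has three steps.

\smallskip\noindent\textbf{Step I: a perturbed maximum is attained away from $a$ and $b$.}
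Fix $a<t_1<t_2<b$ and $\sigma_1,\sigma_2\in C^1([a,b])$ with
\begin{gather*}
\sigma_1(a)<0,\qquad\sigma_1'=-1\text{ on }[a,t_1],\qquad\sigma_1=1\text{ on }[t_2,b],\\
\sigma_2(b)<0,\qquad\sigma_2'=1\text{ on }[t_2,b],\qquad\sigma_2=1\text{ on }[a,t_1].
\end{gather*}
Lemma \ref{perturb} and its mirror image give positive functions $P_1$ on $(a_\eta,b]$ and $P_2$ on $[a,b_\eta)$ such that
\begin{equation}\label{Ei}
|E_i-\eta\sigma_i|\le\eta^2,\qquad E_1'\le\eta\sigma_1'+\eta^2,\qquad E_2'\ge\eta\sigma_2'-\eta^2,
\end{equation}
with $G_1\to-\infty$ at $a_\eta$ and $G_2\to+\infty$ at $b_\eta$. We normalize $G_i(t_1)=g(t_1)$. Then
\begin{equation}\label{close}
G_i=g+O(\eta)\quad\text{on every compact subset of }(a,b).
\end{equation}
Let $\phi\in C^2(\R^{n-1})$ satisfy
\begin{equation}\label{phi}
\lim_{|z|\to\infty}\phi(z)=+\infty,\qquad|\nabla\phi|^2\le\kappa\eta .
\end{equation}
Here $\kappa=\kappa(p,f)>0$ is chosen so that, for $\eta\le1/4$, the quantity $\Lambda=(1+|\nabla\phi|^2)^{p/2}$ satisfies $\Lambda\le2$ and $(\Lambda-1)\max|W'|\le\eta/4$. With $\bar v$ as in \eqref{trunc}, define
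\[
Z(v,x,y):=G_1(\bar v(x))-x_n-G_2(\bar v(y))+y_n-\phi(x'-y')
\]
for $v\in\mathcal U$, $v(x)>a_\eta$ and $v(y)<b_\eta$.

We claim that there are a compact interval $I\subset(a,b)$ and $\eta_0,C_*>0$, independent of $\eta$ and $\phi$, with the following properties. Let
\[
\mathcal T:=\{(v,x,y):v\in\mathcal U,\ v(x)\in I,\ v(y)\in I\}.
\]
Then for $\eta<\eta_0$,
\begin{gather}
Z\text{ attains its maximum at a point of }\mathcal T\text{ where }D^2\phi(x'-y')\ge-C_*\eta\,\mathrm{Id},\label{claim1}\\
|Z-D+\phi(x'-y')|\le C_*\eta\quad\text{on }\mathcal T.\label{claim2}
\end{gather}

Each of the five terms of $Z$ is bounded above; for $-x_n$ and $y_n$ this follows from \eqref{lim}. So each of them is bounded along a maximizing sequence. After a translation in $x'$, the compactness of $\mathcal U$ provides a maximum point $(v,x,y)$. With $w_i=G_i(\bar v)$ we have
\[
\nabla w_1(x)=\nabla w_2(y)=\xi:=(\nabla\phi(x'-y'),1),\qquad|\xi|^p=\Lambda\in[1,2].
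\]
In particular $x$ and $y$ are not critical points of $\bar v$, so they lie in $\Omega_v$. Lemma \ref{modica} gives $\Lambda P_1\le W$ at $v(x)$ and $\Lambda P_2\le W$ at $v(y)$. Thus $E_1(v(x))\le0$ and $E_2(v(y))\le0$, and \eqref{Ei} implies
\[
v(x)<t_2,\qquad v(y)>t_1 .
\]
By \eqref{chg}, the values $S_1:=\Delta_pw_1(x)$ and $S_2:=-\Delta_pw_2(y)$ are
\[
S_1=\frac{-\Lambda E_1'-(\Lambda-1)W'}{(p'P_1)^{1/p'}}\big(v(x)\big),\qquad
S_2=\frac{\Lambda E_2'+(\Lambda-1)W'}{(p'P_2)^{1/p'}}\big(v(y)\big).
\]
If $v(x)\le t_1$, the first numerator is at least $\eta-\eta^2-\eta/4\ge\eta/2$. The same holds for the second numerator if $v(y)\ge t_2$. Hence
\begin{equation}\label{ends}
\begin{split}
S_1&\ge\tfrac\eta2\big(p'W(v(x))\big)^{-1/p'}\quad\text{if }v(x)\le t_1,\\
S_2&\ge\tfrac\eta2\big(p'W(v(y))\big)^{-1/p'}\quad\text{if }v(y)\ge t_2 .
\end{split}
\end{equation}
On $[t_1,t_2]$ the $P_i$ are bounded below by a positive constant when $\eta$ is small. So in all cases $S_1,S_2\ge-C_0\eta$, with $C_0$ independent of $\eta$ and $\phi$.

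Now apply Lemma \ref{twopoint} with $\Psi(z)=z_n+\phi(z')$. If $\lambda$ is the least eigenvalue of $D^2\phi(x'-y')$, we obtain
\[
-2C_0\eta\le S_1+S_2\le c(p)\min\{0,\lambda\},\qquad c(p)>0 .
\]
This gives the lower bound for $D^2\phi$. It also gives $S_1,S_2\le C_0\eta$. As $W(a)=W(b)=0$, \eqref{ends} then confines $v(x)$ and $v(y)$ to a fixed compact interval $I\subset(a,b)$. This proves \eqref{claim1}, and \eqref{claim2} follows from \eqref{close}.

\smallskip\noindent\textbf{Step II: the supremum of $D$ is finite and attained.}
By \eqref{lim}, $x_n$ and $y_n$ are bounded on $\mathcal T$, so $\tau:=\sup_{\mathcal T}D$ is finite. Take $\phi(z)=\eta\sqrt{1+|z|^2}$ in Step I. Then $\max Z\le\tau+C_*\eta$. Letting $\eta\to0$ at a fixed triple and using \eqref{close}, we find
\begin{equation}\label{osc}
\psi_v(x)-\psi_v(y)\le\tau\qquad\text{for all }v\in\mathcal U\text{ and all }x,y\in\Omega_v .
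\end{equation}

A sequence in $\mathcal T$ with $x'-y'$ bounded has a convergent subsequence after translation in $x'$. Hence for $\eps>0$ the function $D-\eps\log(1+|x'-y'|)$ attains its maximum over $\mathcal T$. Let $D_\eps$ and $R=R_\eps$ be the values of $D$ and $|x'-y'|$ at a maximum point. Then $D_\eps\to\tau$ as $\eps\to0$. If $R_\eps$ is bounded along some sequence $\eps\to0$, it follows that $\tau$ is attained.

Suppose instead that $R_\eps\to\infty$. Fix $\Phi\in C^2([0,\infty))$, vanishing near $0$, such that $\Phi(r)\ge2(\sqrt r-1)$ with equality for $r\ge1/2$. We apply Step I with
\[
\phi(z)=\eps\,\Phi(|z|/R),\qquad\eta=\frac{\eps}{4C_*R^2}.
\]
Since $|\nabla\phi|^2\le C\eps^2/R^2$, condition \eqref{phi} holds for small $\eps$. Let $(v,x,y)$ be the point given by \eqref{claim1}, and put $r=|x'-y'|/R$. Using $\Phi(1)=0$, \eqref{claim2} and the definition of $D_\eps$, we get
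\[
D_\eps-C_*\eta\le Z(v,x,y)\le D_\eps+\eps\log\frac{1+rR}{1+R}-\eps\Phi(r)+C_*\eta .
\]
Therefore $2(\sqrt r-1)\le\log(r+R^{-1})+R^{-2}$. This keeps $r$ in a compact subset of $(0,\infty)$. As $2(\sqrt r-1)>\log r$ for $r\neq1$, we conclude that $r\to1$, and so $\Phi''(r)\to-1/2$. But the Hessian bound in \eqref{claim1}, taken in the radial direction, reads $\Phi''(r)\ge-1/4$. This contradiction shows that $\tau$ is attained.

\smallskip\noindent\textbf{Step III: conclusion.}
Let $D(v,x,y)=\tau$. By \eqref{osc}, $c_+=\psi_v(x)$ is the maximum and $c_-=\psi_v(y)$ is the minimum of $\psi_v$. Lemma \ref{equality} gives $v=g^{-1}(x_n+c_\pm)$ in $\Sigma_{c_\pm}$.

In case (i) the interval $g((a,b))$ is unbounded, so $\Sigma_{c_+}$ and $\Sigma_{c_-}$ intersect. They also intersect in case (ii), because $v$ is non-decreasing in $x_n$ and runs through all of $(a,b)$ in each of them. In both cases $\tau=c_+-c_-=0$, and by \eqref{osc} the function $\psi_u$ is constant. So $\nabla_{x'}u=0$ in $\Omega_u$.

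In case (iii) the same argument covers the intervals of infinite width. If the width is finite, then $g$ is bounded, and \eqref{osc} shows that $x_n$ is bounded on $\Omega_u$. Lemma \ref{slab} again gives $\nabla_{x'}u=0$ in $\Omega_u$.

The transition interval was arbitrary, so Lemma \ref{wells} yields $\nabla_{x'}u=0$ in $\{W(u)>0\}$. Elsewhere $\nabla u=0$ by Lemma \ref{modica}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Since $u$ is not constant, Lemmas \ref{modica} and \ref{wells} show that a transition interval $(a,b)$ exists. Each endpoint $t_0$ is either an interior minimum point of $W$ or one of $\pm1$. Hence $f(t_0)=0$ and $W(t)\le C(t-t_0)^2$. As $p\le2$, $g$ maps $(a,b)$ onto $\R$. By Step III above $\psi_u$ is a constant $c$, and Lemma \ref{equality} gives $u=g^{-1}(x_n+c)$ in $\Rn$.
\end{proof}

\medskip
We turn to Theorem \ref{thm2}, whose hypotheses are assumed until the end of its proof. Let
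\[
g(t)=\int_{-1}^t(p'W)^{-1/p},\qquad L=g(1)<\infty .
\]
Let $h=g^{-1}$ on $[0,L]$, extended by $-1$ to the left and by $1$ to the right. Then $h\in C^1(\R)$ and $((h')^{p-1})'=W'(h)$ in $\R$. In $(0,L)$ the function $h$ is $C^2$ and $h'>0$. If $d$ is smooth with $|\nabla d|=1$ and $c\in\R$, then
\begin{equation}\label{hd}
\Delta_p\,h(c-d)=W'(h(c-d))-h'(c-d)^{p-1}\Delta d .
\end{equation}
Since $f$ is non-increasing near $\pm1$, the weak comparison principle holds in balls for sub- and supersolutions of \eqref{eq} whose values are all close to $1$, or all close to $-1$.

Let $\varrho$ solve $\varrho''=\frac32\varrho^2$ with $\varrho(0)=1$ and $\varrho'(0)=0$. Then $1+\varrho'^2=\varrho^3$, so $\varrho$ is even and blows up at $\pm T$, where $T=\int_1^\infty(r^3-1)^{-1/2}dr<\infty$. Our barriers are built on the closed set
\[
K:=\{x:|x_n|<T,\ |x'|\ge\varrho(x_n)\}.
\]
We take principal curvatures with the sign that makes them positive for a ball. Their sum on $\partial K$ is
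\begin{equation}\label{mc}
\frac{\varrho''}{(1+\varrho'^2)^{3/2}}-\frac{n-2}{\varrho\,(1+\varrho'^2)^{1/2}}=\Big(\frac72-n\Big)\varrho^{-5/2}<0 .
\end{equation}
This is the only place where $n\ge4$ is used.

\begin{lemma}\label{sweep}
Let $v:O\to[-1,1]$ be a continuous weak supersolution of $-\Delta_pv=f(v)$ in an open set $O$, and let $N$ be the closure in $O$ of $\{v<1\}$. Let $K_t$ be translates of dilates of $K$, depending continuously on $t$ in an interval. Assume that one compact subset of $O$ contains all the sets $N\cap\{\dist(\cdot,K_t)\le L\}$. If
\begin{equation}\label{under}
g(v)+\dist(\cdot,K_t)\ge L\quad\text{in }O
\end{equation}
holds for one value of $t$, then it holds for all $t$.
\end{lemma}

\begin{proof}
The set of $t$ satisfying \eqref{under} is closed. The inequality is automatic outside $N$ and outside the given compact set. So this set of $t$ is also open, provided that \eqref{under} implies strict inequality on $N$.

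Suppose that \eqref{under} holds, with equality at some $x_0\in N$. Let $z_0$ be a point of $K_t$ nearest to $x_0$, and let $\ell=|x_0-z_0|\in[0,L]$. By \eqref{under}, $v=1$ on $K_t\cap O$. Hence $x_0$ is not interior to $K_t$, and $z_0\in\partial K_t$. The principal curvatures $k_i$ at $z_0$ satisfy $1+\ell k_i\ge0$, and $\sum k_i<0$ by \eqref{mc}.

Choose a compact smooth domain $K'\subset\operatorname{int}K_t\cup\{z_0\}$ with $z_0\in\partial K'$, whose curvatures at $z_0$ are $k_i'=k_i+\delta$. Here $\delta>0$ is so small that $\sum k_i'<0$. Then $z_0$ is the only point of $K'$ nearest to $x_0$, and $1+\ell k_i'>0$. So the signed distance $d$ to $\partial K'$, positive outside $K'$, is smooth near $x_0$, and
\[
\Delta d(x_0)=\sum_i\frac{k_i'}{1+\ell k_i'}\le\sum_ik_i'<0 .
\]
By \eqref{hd} the functions $\varphi_\eps=h(L+\eps-d)$ are subsolutions in a fixed neighborhood of $x_0$. By \eqref{under}, $\varphi_0\le v$. Where $0<d<L$, the function $\varphi_0$ is a strict classical subsolution with non-zero gradient, so $\varphi_0<v$ there by the supersolution form of \eqref{visc}. Since $\varphi_0(x_0)=v(x_0)$, we must have $\ell\in\{0,L\}$.

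Let $B$ be a ball centered at $x_0$, of radius less than $L$. We take it so small that the above holds near $\overline B$ and that, for small $\eps$, the weak comparison principle applies to $\varphi_\eps$ and $v$ in $B$. We check that each $x\in\partial B$ has a neighborhood in which $\varphi_\eps\le v$ for small $\eps$.
\begin{itemize}
\item If $d(x)>L$, then $\varphi_\eps=-1$ near $x$.
\item If $d(x)=L$, then $\ell=L$. As $x\ne x_0$, the point of $K'$ nearest to $x$ is not $z_0$, so it is interior to $K_t$. Thus $\dist(x,K_t)<L$, and $v(x)>-1=\varphi_0(x)$.
\item If $0<d(x)<L$, then $v(x)>\varphi_0(x)$.
\item If $d(x)\le0$, then $\ell=0$ and $x\in K'\setminus\{z_0\}$, so $v=1$ near $x$.
\end{itemize}
By compactness there is $\eps>0$ such that $\varphi_\eps\le v$ on $\partial B$, and hence in $B$. If $\ell=L$, this contradicts $v(x_0)=-1$. If $\ell=0$, it gives $v=1$ near $x_0$, which contradicts $x_0\in N$.
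\end{proof}

For $H\ge0$ put $\beta_H(x)=h(H-|x_n|)$. We say that a function is \emph{monotone symmetric} if it depends only on $(|x'|,|x_n|)$ and is non-decreasing in $|x'|$ and non-increasing in $|x_n|$. An \emph{$(R,H)$-solution} is a monotone symmetric $v\in C(\Rn)\cap W^{1,p}_{\loc}(\Rn)$ such that
\[
-1\le v\le\beta_H,\qquad v=\beta_H\ \text{ for }|x'|\ge R,\qquad-\Delta_pv=f(v)\ \text{ for }|x'|<R .
\]
The next lemma bounds the height of such a solution by the size of its neck, independently of $R$.

\begin{lemma}\label{height}
Let $v$ be an $(R,H)$-solution with $v(0)<1$ and $v(se_1)=1$ for some $s>0$. Then
\[
H\le H_0(s):=T(s+L+1)+2L .
\]
\end{lemma}

\begin{proof}
Suppose $H>H_0(s)$. Then $H>L$, so $\beta_H$ solves \eqref{eq}. We first note that $v$ is a supersolution in $\Rn$. Let $0\le\varphi\in C_c^\infty(\Rn)$ and $\chi=\min\{1,(\beta_H-v)/\eps\}$. Test the equation of $v$ with $\varphi\chi$, test that of $\beta_H$ with $\varphi(1-\chi)$, and add. The terms containing $\nabla\chi$ have a non-positive sum, by the monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$. Letting $\eps\to0$ gives
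\[
\int|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi\ge\int f(v)\varphi .
\]

Let $\mu=s+L+1$, so that $\mu T+L<H-L$. In $O=\{|x'|>s\}$ define $\tilde v=v$ for $x_n\ge0$ and $\tilde v=1$ for $x_n\le0$. This function is continuous. It is a supersolution, as one sees by testing the inequality for $v$ with $\varphi(x',|x_n|)$ and using $f(1)=0$.

We apply Lemma \ref{sweep} to $\tilde v$ and $K_t=\mu K-te_n$, $t\ge0$. A point of $N$ within distance $L$ of $K_t$ satisfies $|x'|\ge s+1$ and $0\le x_n\le\mu T+L$. It also satisfies $|x'|\le R$, because $\beta_H=1$ for $|x_n|\le H-L$. So the compactness hypothesis holds. Inequality \eqref{under} is clear for large $t$, and therefore holds for $t=0$. Since $v$ is even in $x_n$, and $\dist(x,\mu K)>L$ for $|x'|\le s$, we obtain
\[
g(v)+\dist(\cdot,\mu K)\ge L\quad\text{in }\Rn .
\]

Next we apply Lemma \ref{sweep} to $v$ in $O=\Rn$, with $K_t=tK$ for $0<t\le\mu$. The relevant points of $N$ now lie in $\{|x'|\le R,\ |x_n|\le\mu T+L\}$. At the origin we get $g(v(0))+t\ge L$ for all small $t>0$. Hence $v(0)=1$, a contradiction.
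\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The zeros of $f$ in $(-1,1)$ do not accumulate at $\pm1$. Indeed, by monotonicity $f$ would then vanish on an interval ending at $\pm1$, and so would $W$. We can therefore fix $\theta\in(-1,1)$ such that
\begin{equation}\label{theta}
\max_{[\theta,1]}W<W(t)\qquad\text{whenever }|t|<1\text{ and }f(t)=0 .
\end{equation}

\smallskip\noindent\textbf{Step I: for $0<\rho<R$ there are $H$ and an $(R,H)$-solution with $v(\rho e_1)=\theta$.}
Write $f=f_1-f_2$ on $[-1,1]$, with $f_1,f_2$ bounded, continuous and non-decreasing on $\R$. Let $H^*=H_0(R)+1$ and $Q=\{|x'|<R,\ |x_n|<H^*+1\}$. Let $\mathcal K\subset C(\overline Q)$ be the closed convex set of monotone symmetric functions with values in $[-1,1]$. For $(v,H)\in\mathcal K\times[0,H^*]$ let $V=S(v,H)$ be the unique weak solution of
\[
-\Delta_pV+f_2(V)=f_1(\min\{v,\beta_H\})\ \text{ in }Q,\qquad V=\beta_H\ \text{ on }\partial Q .
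\]
The operator on the left satisfies the weak comparison principle. Comparing with $-1$ and with $h(H\pm x_n)$ gives $-1\le V\le\beta_H$. By uniqueness, $V$ depends only on $(|x'|,|x_n|)$. The H\"older estimates up to the boundary \cite[Chapter 4]{LU}, together with uniqueness, show that $S$ is continuous and has relatively compact range in $C(\overline Q)$.

To see that $V\in\mathcal K$, let $\hat x$ be the reflection of $x$ in $\{x_1=t\}$, where $t>0$. In $Q\cap\{x_1>t\}$ the right-hand side at $\hat x$ does not exceed that at $x$. On the part of the boundary lying in $\partial Q$ we have $V(\hat x)\le\beta_H(\hat x)=\beta_H(x)=V(x)$. So $V(\hat x)\le V(x)$ by comparison. Similarly, if $\hat x$ is the reflection in $\{x_n=t\}$, then $V(x)\le V(\hat x)$ in $Q\cap\{x_n>t\}$. Here we use that $V=-1$ on the top of $Q$, and that $V=\beta_H$ is non-increasing in $|x_n|$ on its side. Thus $V\in\mathcal K$.

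Let $\pi$ be the projection of $\R$ onto $[0,H^*]$. By Schauder's theorem the map
\[
(v,H)\longmapsto\big(S(v,H),\ \pi(H+\theta-v(\rho e_1))\big)
\]
has a fixed point $(v,H)$. We have $v\le\beta_H$, and in particular $v=-1$ for $|x_n|\ge H$. So the extension of $v$ by $\beta_H$ is an $(R,H)$-solution.

If $v(\rho e_1)>\theta$, then $H=0$ and $v\equiv-1$, which is absurd. If $v(\rho e_1)<\theta$, then $H=H^*$, $v(0)<1$ and $v(Re_1)=1$, which contradicts Lemma \ref{height}. Hence $v(\rho e_1)=\theta$.

\smallskip\noindent\textbf{Step II: there is $\rho>0$ such that, for all $R>2\rho$, these solutions satisfy $v(2\rho e_1)=1$.}
We need a dead core estimate of a classical type (see \cite{Va}). Let $\gamma=n^{-1/p}$ and $\varphi(x)=h(L-\gamma|x|)$. For small $|x|$ the monotonicity of $W'$ near $1$ gives
\[
h'(L-\gamma|x|)^{p-1}=-\int_{L-\gamma|x|}^LW'(h)\le-\gamma|x|\,W'(\varphi).
\]
It follows that $\Delta_p\varphi\ge n\gamma^pW'(\varphi)=W'(\varphi)$. By comparison there are $r_0,\eps_0>0$ such that every solution $v\le1$ in a ball $B_{r_0}(x_0)$ satisfies
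\begin{equation}\label{core}
v\ge1-\eps_0\ \text{ in }B_{r_0}(x_0)\quad\Longrightarrow\quad v(x_0)=1 .
\end{equation}

Suppose the assertion of this step is false. Then for each integer $j\ge1$ there is an $(R_j,H_j)$-solution $v_j$ with $R_j>2j$, $v_j(je_1)=\theta$ and $v_j(2je_1)<1$. Along a subsequence, $v_j(\cdot+je_1)$ converges in $C^1_{\loc}$ to a function $V(x_1,x_n)$ which solves \eqref{eq} in $\R^2$. It is non-decreasing in $x_1$, even in $x_n$ and non-increasing in $|x_n|$, and $V(0)=\theta$.

The limit $U(x_n)=\lim_{x_1\to+\infty}V(x_1,x_n)$ is a one-dimensional solution, so $|U'|^p-p'W(U)$ is constant. Moreover $U'(0)=0$ and $U(0)\ge\theta$. Hence $U_\infty=\lim_{x_n\to\infty}U(x_n)$ satisfies $f(U_\infty)=0$ and $W(U_\infty)=W(U(0))$. By \eqref{theta} we conclude that
\[
U_\infty=\pm1,\qquad U(0)=1,\qquad|U'|^p=p'W(U).
\]

Suppose $U_\infty=-1$. Since $L<\infty$, we have $U=-1$ for large $|x_n|$, and the same holds for $V\le U$. Lemma \ref{slab} in dimension two shows that $V$ does not depend on $x_1$. This contradicts $V(0)=\theta<U(0)$.

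Thus $U\equiv1$. So there is $s>0$ such that $v_j\ge1-\eps_0$ in $B_{r_0}((j+s)e_1)$ for all large $j$ in the subsequence. By \eqref{core} and monotonicity, $v_j(2je_1)=1$ for such $j\geq s$. This is again a contradiction.

\smallskip\noindent\textbf{Step III: conclusion.}
Fix $\rho$ as in Step II. The solutions of Step I have $v(0)\le\theta<1$, so Lemma \ref{height} gives $H\le H_0(2\rho)$ for all $R>2\rho$. Letting $R\to\infty$ along a subsequence, we obtain a solution $v$ of \eqref{eq} in $\Rn$ with
\[
v=-1\ \text{ for }|x_n|\ge H_0(2\rho),\qquad v(\rho e_1)=\theta,\qquad v(2\rho e_1)=1 .
\]
Let $M=H_0(2\rho)+1$. Define $u=v$ for $x_n\le M$ and $u=h(x_n-M)$ for $x_n\ge M$. Both $v$ and $h(x_n-M)$ equal $-1$ for $M-1\le x_n\le M$, so $u$ solves \eqref{eq}. It equals $-1$ for $x_n\le-M$ and $1$ for $x_n\ge M+L$, so \eqref{lim} holds. A function of a single Euclidean variable satisfying \eqref{lim} must be a function of $x_n$. Since $u(\rho e_1)\ne u(2\rho e_1)$, the solution $u$ is not one-dimensional.
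\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Here $W(t)=(1-t^2)^m/(2m)$. The only transition interval is $(-1,1)$, and its width is infinite exactly when $p\le m$. The function $f$ is continuous and piecewise monotone, vanishes at $\pm1$, and decreases near these points. Apply Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

\section{Appendix}
\subsection{Proof of the two-point inequality}
\begin{proof}[Proof of Lemma \ref{twopoint}]
Let $M=D^2\Psi(x_0-y_0)$ and $\delta>0$. By the theorem on sums \cite[Theorem 3.2]{CIL} there are symmetric matrices $X,Y$ such that $(\xi,X)$ is a limit of second order superjets of $w_1$ at points tending to $x_0$, $(\xi,Y)$ is a limit of subjets of $w_2$ at points tending to $y_0$, and
\[
\langle X\alpha,\alpha\rangle-\langle Y\beta,\beta\rangle\le\langle(M+2\delta M^2)(\alpha-\beta),\alpha-\beta\rangle\qquad\text{for all }\alpha,\beta\in\Rn .
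\]
Taking $\beta=\alpha$ gives $X-Y\le0$. Taking $\beta=-\alpha$ shows that the least eigenvalue of $X-Y$ is at most $4(\lambda+2\delta\lambda^2)$. Let
\[
A=|\xi|^{p-2}\,\mathrm{Id}+(p-2)|\xi|^{p-4}\,\xi\otimes\xi\ \ge\ \min\{1,p-1\}|\xi|^{p-2}\,\mathrm{Id}.
\]
By \eqref{visc} and continuity, $\operatorname{tr}(AX)\ge F_1(x_0)$ and $\operatorname{tr}(AY)\le F_2(y_0)$. Hence
\[
F_1(x_0)-F_2(y_0)\le\operatorname{tr}\big(A(X-Y)\big)\le4\min\{1,p-1\}|\xi|^{p-2}\min\{0,\lambda+2\delta\lambda^2\}.
\]
It remains to let $\delta\to0$.
\end{proof}

\subsection{Proof of the gradient estimate for continuous nonlinearities}
\begin{proof}[Proof of Lemma \ref{modica}]
Let $0<\eta<\delta$. On $[-1,1]$ set
\[
P_1(t)=W(t)+\delta-\eta t,\qquad P_2(t)=W(t)+\delta+\eta t,
\]
and let $G_1,G_2$ be given by \eqref{PEG} with $G_i(0)=0$. Consider
\[
G_1(v(x))-G_2(v(y))-|x-y|
\]
as a function of $x,y\in\Rn$ and of the solution $v$ of \eqref{eq}. The $G_i$ are bounded, and the set of solutions is compact and translation invariant. So the supremum is attained.

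Suppose that $x\neq y$ at a maximum point. Then the gradients of $G_1(v)$ at $x$ and of $G_2(v)$ at $y$ have length one. By \eqref{chg}, $\Delta_pG_1(v)$ is positive at $x$ and $\Delta_pG_2(v)$ is negative at $y$. This contradicts Lemma \ref{twopoint}.

Hence $x=y$, and the supremum is at most $\max|G_1-G_2|$. Letting $\eta\to0$, we see that $G(v)$ is $1$-Lipschitz for every solution $v$, where $G'=(p'(W+\delta))^{-1/p}$. That is, $|\nabla v|^p\le p'(W(v)+\delta)$. We conclude by letting $\delta\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AX} B. Andrews and C. Xiong, Gradient estimates via two-point functions for elliptic equations on manifolds, \emph{Adv. Math.} 349 (2019).
\bibitem{BBG} M. T. Barlow, R. F. Bass and C. Gui, The Liouville property and a conjecture of De Giorgi, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{BHM} H. Berestycki, F. Hamel and R. Monneau, One-dimensional symmetry of bounded entire solutions of some elliptic equations, \emph{Duke Math. J.} 103 (2000).
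\bibitem{CGS} L. Caffarelli, N. Garofalo and F. Seg\`ala, A gradient bound for entire solutions of quasi-linear equations and its consequences, \emph{Comm. Pure Appl. Math.} 47 (1994).
\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).
\bibitem{DS} L. Damascelli and B. Sciunzi, Harnack inequalities, maximum and comparison principles, and regularity of positive solutions of $m$-Laplace equations, \emph{Calc. Var. Partial Differential Equations} 25 (2006).
\bibitem{DiBe} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 7 (1983).
\bibitem{DT} R. Dutta and P.-D. Thizy, A symmetry problem for some quasi-linear equations in Euclidean space, arXiv preprint, July 2024.
\bibitem{EFMS} F. Esposito, A. Farina, L. Montoro and B. Sciunzi, On the Gibbons' conjecture for equations involving the $p$-Laplacian, \emph{Math. Ann.} 382 (2022).
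\bibitem{Fa} A. Farina, Symmetry for solutions of semilinear elliptic equations in $\R^N$ and related conjectures, \emph{Ricerche Mat.} 48 (1999), suppl.
\bibitem{FSV} A. Farina, B. Sciunzi and E. Valdinoci, Bernstein and De Giorgi type problems: new results via a geometric approach, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008).
\bibitem{FV} A. Farina and E. Valdinoci, 1D symmetry for solutions of semilinear and quasilinear elliptic equations, \emph{Trans. Amer. Math. Soc.} 363 (2011).
\bibitem{GG} N. Ghoussoub and C. Gui, On a conjecture of De Giorgi and some related problems, \emph{Math. Ann.} 311 (1998).
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{HM} D. Hoffman and W. H. Meeks III, The strong halfspace theorem for minimal surfaces, \emph{Invent. Math.} 101 (1990).
\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990).
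\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.
\bibitem{Le} P. Le, An improved strong comparison principle for singular $p$-Laplace equations, with applications, arXiv:2609.07877 (2026).
\bibitem{LWW} Y. Liu, K. Wang and J. Wei, On a free boundary problem and minimal surfaces, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).
\bibitem{Mo} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem{Sa} O. Savin, Regularity of flat level sets in phase transitions, \emph{Ann. of Math.} (2) 169 (2009).
\bibitem{Tol} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{J. Differential Equations} 51 (1984).
\bibitem{Va} J. L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations, \emph{Appl. Math. Optim.} 12 (1984).
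\end{thebibliography}

\end{document}
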